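\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Leb}{\mathcal{L}}
\newcommand{\Pone}{\mathcal{P}_1}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dive}{\operatorname{div}}

\begin{document}

\title[Domination of plans by maps]
{A strategy for all convex transport costs at once: domination of plans by maps in the convex order}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every transport plan on $\R^d$ with absolutely continuous source and finite first moments can be replaced by a single transport map which costs no more for all convex costs $c(x-y)$ simultaneously, and by another one which costs no less. More precisely, every plan whose displacement is minimal or maximal in the convex order is induced by a map. This solves the Monge problem for every lower semicontinuous criterion that is monotone in the convex order, including problems with arbitrarily many convex side constraints. The upper bound extends to any number of marginals. The proof rests on an estimate for almost optimal plans whose constant depends neither on the cost nor on the dimension. Conversely, no non-convex continuous cost can be added to the statement, and the statement fails as soon as one projection of the source on a hyperplane is not absolutely continuous.
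\end{abstract}

\maketitle

\section{Introduction}

Let $\mu$ and $\nu$ belong to the set $\Pone$ of probability measures on $\R^d$ with finite first moment. For a cost $c$, the Monge problem asks for a \emph{transport map} $T$, that is, a map with $T_\#\mu=\nu$, which minimizes $\int c(x-T(x))\,d\mu$. Its relaxation minimizes $\int c(x-y)\,d\gamma$ over the set $\Pi(\mu,\nu)$ of \emph{transport plans}, the probability measures on $\R^d\times\R^d$ with marginals $\mu$ and $\nu$. The basic question is whether some optimal plan is induced by a map, $\gamma=({\rm id},T)_\#\mu$. When $\mu\ll\Leb^d$ and $c$ is strictly convex, the map is obtained by differentiating a solution of the dual problem (see \cite{GaMc}, and \cite{Vil} for the general theory).

Without strict convexity the question is much harder. The case of norms, started by Sudakov \cite{Sud}, took a long series of works (\cite{EvaGan}, \cite{CafFelMcC}, \cite{AmbPra}, \cite{AmbKirPra}, \cite{Car}, \cite{ChaDeP}, \cite{BiaDan}). Carlier, De Pascale and Santambrogio \cite{CDS} proposed to treat a general convex cost by decomposing the plan along the faces of the cost, and carried this out for $h(\|x-y\|)$ in the plane. They observed that this leads to problems with convex constraints, for which dual solutions may not exist. Classes of constrained and $L^\infty$ problems are solved in \cite{ChaDepJuu} and \cite{JimSan}, and further costs in \cite{LMX}. Bianchini and Bardelloni \cite{BiaBar} obtained a decomposition, and an optimal map, for every finite superlinear convex cost, and indicated in a remark how to allow infinite values. In all these results one cost is fixed, the plan is optimal for it, and the map is built for that cost.

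In the present paper we show that neither the cost nor the optimality of the plan is needed. If $\mu\ll\Leb^d$, then for \emph{every} $\gamma\in\Pi(\mu,\nu)$ there are transport maps $T_-$ and $T_+$ from $\mu$ to $\nu$ such that
\begin{equation}\label{sandwich}
\int c(x-T_-(x))\,d\mu\ \le\ \int c(x-y)\,d\gamma\ \le\ \int c(x-T_+(x))\,d\mu
\end{equation}
for \emph{every} lower semicontinuous convex function $c:\R^d\to\R\cup\{+\infty\}$. The maps do not depend on $c$. For $d=1$ this is the classical extremal property of the two monotone rearrangements (see \cite{Tch}). For $d\ge2$ the maps must depend on $\gamma$, because different convex costs have different optimal plans. Inequality \eqref{sandwich} says that splitting mass is never useful, however convex costs are combined or constrained. Our proof uses no faces, no transport rays and no regularity of disintegrations.

The paper contains the following results:
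\begin{itemize}
\item a quantitative estimate, with optimal exponent and a universal constant, showing that a plan is either close to a map or can be substantially improved in the convex order (Section \ref{constrained});
\item the main theorem, which says that all extremal plans for the convex order are maps and gives \eqref{sandwich}, with its consequences for nonlinear and multi-marginal Monge problems (Section \ref{appl});
\item two converse statements, showing that the class of costs cannot be enlarged and that all projections of $\mu$ on hyperplanes must be absolutely continuous (Section \ref{converse}).
\end{itemize}

\section{Strategy of domination}\label{strategy}

Let $\C$ be the cone of convex Lipschitz functions on $\R^d$. For $\lambda,\lambda'\in\Pone$ the \emph{convex order} is defined by
$$\lambda\preceq\lambda'\quad\Longleftrightarrow\quad\int k\,d\lambda\le\int k\,d\lambda'\ \text{ for all }k\in\C.$$
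By monotone convergence, the inequality then holds for all lower semicontinuous convex functions with values in $\R\cup\{+\infty\}$.

We denote by $\lambda_\gamma$ the law of the displacement $x-y$ under a plan $\gamma$, and we write $\gamma=\mu(dx)\gamma_x(dy)$. To treat both inequalities of \eqref{sandwich} together, we fix a sign $\sigma\in\{1,-1\}$ and set
$$\A_\sigma(\gamma):=\Big\{\gamma'\in\Pi(\mu,\nu)\;:\;\sigma\!\int k\,d\lambda_{\gamma'}\le\sigma\!\int k\,d\lambda_\gamma\ \text{ for all }k\in\C\Big\}.$$
We call $\gamma$ \emph{$\sigma$-extremal} if $\lambda_{\gamma'}=\lambda_\gamma$ for all $\gamma'\in\A_\sigma(\gamma)$. We also say \emph{minimal} when $\sigma=1$ and \emph{maximal} when $\sigma=-1$.

The strategy has four steps.
\begin{itemize}
\item By Lemma \ref{soft} below, it suffices to prove that compactly supported extremal plans are induced by maps.
\item Such a plan $\gamma$ solves the constrained problem
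\begin{equation}\label{secondary}
\min\Big\{J(\gamma'):=\frac\sigma2\int|x-y|^2\,d\gamma'\;:\;\gamma'\in\A_\sigma(\gamma)\Big\},
\end{equation}
because all competitors have the same displacement law.
\item A Lagrange multiplier for \eqref{secondary} would be a convex function. We only use approximate multipliers: for each $\eta>0$ there is $k\in\C$ such that the solutions of \eqref{secondary} are optimal up to $\eta$, without constraints, for the cost $\sigma(\frac12|\cdot|^2+k)$. Nothing is known about $k$ as $\eta\to0$.
\item We therefore need to show that almost optimal plans for such a cost almost do not split mass, uniformly in $k$. For this we add a linear term $\xi\cdot y$ to the dual potential. The Laplacian in $\xi$ of the resulting value function is bounded by the divergence in $x$ of a bounded vector field, and an integration by parts eliminates the cost.
\end{itemize}

\begin{lem}\label{soft}
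Let $\mu,\nu\in\Pone$ and $\gamma\in\Pi(\mu,\nu)$.
\begin{enumerate}
\item[(i)] The set $\A_\sigma(\gamma)$ is weakly compact and contains a $\sigma$-extremal plan.
\item[(ii)] If $\gamma$ is $\sigma$-extremal, then its normalized restriction to a Borel set of positive measure is $\sigma$-extremal between its own marginals.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\theta(z)=\sqrt{1+|z|^2}$. For $f\in C^2_c(\R^d)$ and $M$ large, both $M\theta+f$ and $M\theta-f$ belong to $\C$. Hence
\begin{equation}\label{theta}
\lambda\preceq\lambda'\ \text{ and }\ \int\theta\,d\lambda=\int\theta\,d\lambda'\quad\Longrightarrow\quad\lambda=\lambda'.
\end{equation}
The set $\Pi(\mu,\nu)$ is weakly compact. Since the marginals are fixed in $\Pone$, the function $\gamma'\mapsto\int k\,d\lambda_{\gamma'}$ is continuous on it for every $k\in\C$. So $\A_\sigma(\gamma)$ is compact, and $\sigma\int\theta\,d\lambda_{\gamma'}$ has a minimizer $\bar\gamma$ on it. As $\A_\sigma(\bar\gamma)\subset\A_\sigma(\gamma)$, \eqref{theta} shows that $\bar\gamma$ is $\sigma$-extremal.

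For (ii), let $\gamma_0$ be the normalized restriction to a set of measure $m>0$, and let $\gamma_0'\in\A_\sigma(\gamma_0)$. The plan $\gamma+m(\gamma_0'-\gamma_0)$ belongs to $\A_\sigma(\gamma)$. Its displacement law is therefore $\lambda_\gamma$, which gives $\lambda_{\gamma_0'}=\lambda_{\gamma_0}$.
\end{proof}

\begin{rmk}
Selection by a secondary quadratic cost is a classical device (\cite{AmbPra}, \cite{ChaDeP}, \cite{CDS}). Multipliers for the secondary problem of a norm appear in \cite{Dual}. The minimization of a strictly convex functional under a constraint in the convex order is used by Carlier, Dana and Galichon \cite{CDG} in risk sharing. There the sum of the random vectors is prescribed and their laws vary, whereas here the laws are prescribed.
\end{rmk}

\section{Transport problems constrained in the convex order}\label{constrained}

In this section $\mu=\rho\Leb^d$ has compact support and $\nu$ is supported in $\overline{B(0,R)}$. For $\gamma,\gamma'\in\Pi(\mu,\nu)$ we put
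$$S(\gamma,\gamma'):=\iiint|y-y'|\,\gamma_x(dy)\,\gamma'_x(dy')\,\mu(dx).$$
This quantity vanishes exactly when $\gamma$ and $\gamma'$ are induced by the same map. We write $\|Du\|$ for the total variation of $u\in BV(\R^d)$.

\subsection{Almost optimal plans for strongly convex costs}

\begin{thm}\label{estimate}
Let $c:\R^d\to\R$ be such that $c-\frac12|\cdot|^2$ is convex, and set
$$e(\gamma):=\sigma\int c(x-y)\,d\gamma-\min_{\tilde\gamma\in\Pi(\mu,\nu)}\sigma\int c(x-y)\,d\tilde\gamma.$$
For all $\gamma,\gamma'\in\Pi(\mu,\nu)$ and every compactly supported $u\in BV(\R^d)$ with $u\ge0$,
\begin{equation}\label{key}
S(\gamma,\gamma')\le2\sqrt{\pi R\,\|Du\|\,\big(e(\gamma)+e(\gamma')\big)}+2R\,\|\rho-u\|_{L^1}.
\end{equation}
\end{thm}

\begin{proof}
Let $Y=\spt\nu$. The cost is continuous and the supports are compact, so the dual problem has a solution (see \cite{Vil}). That is, there is $\psi\in C(Y)$ such that, with $\phi(x)=\min_{y\in Y}\{\sigma c(x-y)-\psi(y)\}$, the function
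$$G(x,y):=\sigma c(x-y)-\phi(x)-\psi(y)\ge0$$
satisfies $\int G\,d\gamma=e(\gamma)$ for all $\gamma\in\Pi(\mu,\nu)$. For $x,\xi\in\R^d$ and $s>0$ define
$$W(x,\xi):=\max_{y\in Y}\{\xi\cdot y+\psi(y)-\sigma c(x-y)\},\qquad V_s(x):=\E\,W(x,sZ)-W(x,0),$$
where $Z$ is a standard Gaussian vector. Since $W$ is convex in $\xi$, we have $V_s\ge0$. We claim that
\begin{equation}\label{claim}
\int V_s\,u\,dx\le\frac{s^2}2\,R\,\|Du\|.
\end{equation}

To prove this, replace $Y$ by a finite $\eps$-dense subset and $c$ by a mollification, for which $c-\frac12|\cdot|^2$ is still convex. Then replace the maximum by
$$W(x,\xi)=\tau\log\sum_{y\in Y}\exp\Big(\frac{\xi\cdot y+\psi(y)-\sigma c(x-y)}\tau\Big)$$
with $\tau>0$ small. These operations change $W$ by an arbitrarily small multiple of $1+|\xi|$, uniformly for $x\in\spt u$. So it is enough to prove \eqref{claim} for this smooth function.

Let $w_y=w_y(x,\xi)$ be the terms of the sum, normalized so that $\sum_yw_y=1$. The field $b:=\nabla_\xi W=\sum_yw_y\,y$ satisfies $|b|\le R$. We have
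$$\nabla_\xi w_y=\frac{w_y}\tau\sum_{y'}w_{y'}(y-y'),\qquad
\nabla_xw_y=\frac{\sigma w_y}\tau\sum_{y'}w_{y'}\big(\nabla c(x-y')-\nabla c(x-y)\big).$$
Taking the scalar product with $y$, summing, and symmetrizing in $y,y'$, we obtain
\begin{align*}
\Delta_\xi W&=\frac1{2\tau}\sum_{y,y'}w_yw_{y'}\,|y-y'|^2,\\
\sigma\dive_xb&=\frac1{2\tau}\sum_{y,y'}w_yw_{y'}\,(y-y')\cdot\big(\nabla c(x-y')-\nabla c(x-y)\big).
\end{align*}
Since $(x-y')-(x-y)=y-y'$, the convexity of $c-\frac12|\cdot|^2$ gives
\begin{equation}\label{pde}
\Delta_\xi W\le\sigma\dive_xb.
\end{equation}
Integrating by parts in $x$, we get $\int\Delta_\xi W(x,\xi)\,u(x)\,dx\le R\|Du\|$ for every $\xi$. By the heat equation,
$$V_s(x)=\frac12\int_0^{s^2}\E\,\Delta_\xi W(x,\sqrt t\,Z)\,dt,$$
and \eqref{claim} follows.

We return to the original $W$. For $y\in Y$ we have $W(x,\xi)-W(x,0)\ge\xi\cdot y-G(x,y)$. Hence, for $y,y'\in Y$,
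$$W(x,\xi)-W(x,0)\ge\max\{\xi\cdot y,\xi\cdot y'\}-G(x,y)-G(x,y').$$
For $\xi=sZ$ the maximum has expectation $\frac s2\E|Z\cdot(y-y')|$, so
$$\frac s{\sqrt{2\pi}}\,|y-y'|\le V_s(x)+G(x,y)+G(x,y').$$
We integrate this against $\gamma_x(dy)\gamma'_x(dy')\min\{\rho,u\}\,dx$ and use $|y-y'|\le2R$ on the remaining mass. With \eqref{claim}, this gives
$$S(\gamma,\gamma')-2R\|\rho-u\|_{L^1}\le\sqrt{2\pi}\,\Big(\frac s2R\|Du\|+\frac{e(\gamma)+e(\gamma')}s\Big).$$
Taking the infimum over $s>0$ yields \eqref{key}.
\end{proof}

\begin{rmk}
For the quadratic cost, changing $\xi$ amounts to translating $x$. Then \eqref{claim} is the estimate on the heat regularization of a Brenier potential used by Wang and Wang \cite{WaWa}; see also \cite{Rua} for error bounds in that case. For other costs the two variables are different, and \eqref{pde} is what relates them.
\end{rmk}

\subsection{The quadratic cost with a constraint on the displacement law}

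\begin{thm}\label{constr}
For every $\gamma\in\Pi(\mu,\nu)$, problem \eqref{secondary} has a unique solution, and this solution is induced by a map $T$. If $\rho\in BV(\R^d)$, then
\begin{equation}\label{quant}
\Big(\int|y-T(x)|\,d\gamma\Big)^2\le2\pi R\,\|D\rho\|\,\Big|\int|x-y|^2d\gamma-\int|x-T(x)|^2d\mu\Big|.
\end{equation}
\end{thm}

\begin{proof}
Solutions exist by compactness. Let $m$ be the minimal value, and for $\gamma'\in\Pi(\mu,\nu)$ and $k\in\C$ set
$$L(\gamma',k):=J(\gamma')+\sigma\int k\,d\lambda_{\gamma'}-\sigma\int k\,d\lambda_\gamma.$$
Since $\C$ is a cone, $\sup_kL(\gamma',k)$ equals $J(\gamma')$ on $\A_\sigma(\gamma)$ and $+\infty$ elsewhere. The function $L$ is affine in each variable, and continuous in $\gamma'$ on the compact convex set $\Pi(\mu,\nu)$. The minimax theorem \cite{Fan} therefore gives $m=\sup_k\min_{\gamma'}L(\gamma',k)$.

Given $\eta>0$, choose $k\in\C$ with $\min L(\cdot,k)\ge m-\eta$, and take $c=\frac12|\cdot|^2+k$ in Theorem \ref{estimate}. For $\gamma'\in\A_\sigma(\gamma)$,
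$$e(\gamma')=L(\gamma',k)-\min L(\cdot,k)\le J(\gamma')-m+\eta.$$
The constants in \eqref{key} do not depend on $k$, so we may let $\eta\to0$. For all $\gamma',\gamma''\in\A_\sigma(\gamma)$ we obtain
\begin{equation}\label{both}
S(\gamma',\gamma'')\le2\sqrt{\pi R\,\|Du\|\,\big(J(\gamma')+J(\gamma'')-2m\big)}+2R\,\|\rho-u\|_{L^1}.
\end{equation}
If $\gamma'$ and $\gamma''$ are solutions, possibly equal, the square root vanishes. Letting $u\to\rho$ in $L^1$ gives $S(\gamma',\gamma'')=0$, so they are induced by the same map $T$. Finally, \eqref{quant} is \eqref{both} with $u=\rho$, $\gamma'=\gamma$ and $\gamma''=({\rm id},T)_\#\mu$.
\end{proof}

\begin{rmk}
Let $\sigma=1$, let $\mu$ be uniform on $[-\frac12,\frac12]$ and let $\nu=\frac12(\delta_{-1}+\delta_1)$. Let $\gamma$ send $x$ to its sign if $|x|>\eps$ and split the mass evenly otherwise. Then $T$ is the sign function, the left-hand side of \eqref{quant} is $4\eps^2$ and the right-hand side is $8\pi\eps^2$. So the exponent is optimal, and the best constant in place of $2\pi$ is at least $1$.
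\end{rmk}

\section{Application: one map for all convex costs}\label{appl}

\begin{thm}\label{main}
Let $\mu,\nu\in\Pone$ with $\mu\ll\Leb^d$.
\begin{enumerate}
\item[(i)] Every minimal or maximal plan in $\Pi(\mu,\nu)$ is induced by a map, and no other plan in $\Pi(\mu,\nu)$ has the same displacement law.
\item[(ii)] For every $\gamma\in\Pi(\mu,\nu)$ there are transport maps $T_-$ and $T_+$ from $\mu$ to $\nu$ such that \eqref{sandwich} holds for every lower semicontinuous convex function $c:\R^d\to\R\cup\{+\infty\}$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\gamma$ be $\sigma$-extremal. For large $n$, let $\gamma^n$ be its normalized restriction to $B(0,n)\times B(0,n)$. The first marginal of $\gamma^n$ is absolutely continuous, and $\gamma^n$ is $\sigma$-extremal by Lemma \ref{soft}. So $J$ is constant on $\A_\sigma(\gamma^n)$, and $\gamma^n$ solves the corresponding problem \eqref{secondary}. By Theorem \ref{constr} it is induced by a map. Thus, for $\mu$-a.e.\ $x$ and all large $n$, the restriction of $\gamma_x$ to $B(0,n)$ is a multiple of a Dirac mass. It follows that $\gamma_x$ is a Dirac mass.

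If $\lambda_{\gamma'}=\lambda_\gamma$, then $\frac12(\gamma+\gamma')$ has this displacement law too. It is therefore $\sigma$-extremal, hence induced by a map, and this forces $\gamma'=\gamma$. This proves (i). Statement (ii) follows from (i) and Lemma \ref{soft}(i), applied with both signs.
\end{proof}

\begin{cor}\label{criteria}
Let $\mu,\nu\in\Pone$ with $\mu\ll\Leb^d$. Let $\mathcal R:\Pone\to[-\infty,+\infty]$ be nondecreasing, or nonincreasing, for the convex order, and assume that $\gamma\mapsto\mathcal R(\lambda_\gamma)$ is weakly lower semicontinuous on $\Pi(\mu,\nu)$. Then
$$\min\{\mathcal R(\lambda_\gamma)\;:\;\gamma\in\Pi(\mu,\nu)\}$$
has a solution induced by a map. If $\mathcal R$ is strictly monotone, all solutions are induced by maps.
\end{cor}

\begin{proof}
A solution exists by compactness, and we replace it by $T_-$ or $T_+$. Under strict monotonicity every solution is extremal.
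\end{proof}

\begin{rmk}
The corollary applies whenever each sublevel set of $\mathcal R$ is an intersection of sets $\{\lambda:\int c\,d\lambda\le a\}$ with $c$ convex and lower semicontinuous. Besides a single convex cost, this covers:
\begin{itemize}
\item the minimization of $\int c_0(x-y)\,d\gamma$ under any feasible family of constraints $\int c_i(x-y)\,d\gamma\le a_i$, with all the costs convex and lower semicontinuous;
\item the supremum of any family of convex costs, for instance the subspace robust distances of \cite{PaCu};
\item Orlicz norms of $\|x-y\|$ and its essential supremum, for an arbitrary norm.
\end{itemize}
The nonincreasing case covers, for instance, the maximization of $\int\|x-y\|^pd\gamma$ for any norm and any $p\ge1$, when the marginals have finite moments of order $p$.
\end{rmk}

The upper bound in \eqref{sandwich} extends to any number of marginals. For $d=1$ it is the classical fact that comonotone sums are the largest in the convex order.

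\begin{thm}\label{multi}
Let $X_1,\dots,X_N$ be integrable random vectors in $\R^d$, and assume that $X_1$ has a density. There are Borel maps $T_2,\dots,T_N$ such that $T_i(X_1)$ has the law of $X_i$ and
$$\E\,c(X_1+X_2+\dots+X_N)\le\E\,c\big(X_1+T_2(X_1)+\dots+T_N(X_1)\big)$$
for every lower semicontinuous convex function $c:\R^d\to\R\cup\{+\infty\}$.
\end{thm}

\begin{proof}
As in Lemma \ref{soft}(i), we may change the joint law so that $\Sigma=X_1+\dots+X_N$ increases in the convex order and becomes maximal among all couplings of the same marginals. We show that each $X_i$ is then a function of $X_1$.

Let $Y=-(X_2+\dots+X_N)$. Any coupling of the laws of $X_1$ and $Y$ extends to a coupling of the $N$ marginals, by using the conditional law of $(X_2,\dots,X_N)$ given $Y$. The sum for the extension is the displacement of the coupling. So the law of $(X_1,Y)$ is a maximal plan, and by Theorem \ref{main} the sum $\Sigma=X_1-Y$ is a function of $X_1$.

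Now fix $i$. Conditionally on $\Sigma$, let $X_i'$ have the same law as $X_i$ and be independent of $(X_1,\dots,X_N)$. Replacing $X_i$ by $X_i'$ preserves the marginals and gives the sum $\Sigma'=\Sigma+X_i'-X_i$, with $\E[\Sigma'|\Sigma]=\Sigma$. By Jensen's inequality and maximality, $\Sigma'$ has the law of $\Sigma$. Hence $\E\theta(\Sigma')=\E\theta(\Sigma)$, and the strict convexity of $\theta$ gives $X_i'=X_i$ almost surely. The conditional law of $X_i$ given $\Sigma$ is therefore a Dirac mass. So $X_i$ is a function of $\Sigma$, and hence of $X_1$.
\end{proof}

\begin{rmk}
In particular, if a multi-marginal problem whose cost is a concave function of the sum has an optimal plan, then it has a Monge solution. The strictly concave case is due to Gangbo and \'Swi\k{e}ch \cite{GaSw} and Heinich \cite{Hei}. The lower bound in \eqref{sandwich} has no such extension: for the cost $|x_1+x_2+x_3|^2$ there are absolutely continuous marginals for which no minimizer is a graph over $x_1$ \cite{GKR}.
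\end{rmk}

\section{Non-convex costs and singular sources}\label{converse}

\subsection{Non-convex costs}
No further continuous function of the displacement can be included in the first inequality of \eqref{sandwich}.

\begin{prop}
Let $f:\R^d\to\R$ be continuous and not convex. There are $k\in\C$ and a compactly supported plan $\gamma$, with absolutely continuous marginals, such that every transport map between these marginals costs more than $\gamma$ for $k$ or for $f$.
\end{prop}

\begin{proof}
There are points $z_0\ne z_1$ and an affine function $\ell$ such that $f=\ell$ at $z_0$ and $z_1$, and $f>\ell$ on the open segment between them. Let $k$ be the distance to $[z_0,z_1]$. Let $\mu$ be uniform on a ball $B$ of diameter less than $|z_1-z_0|$, and let $\gamma$ split the mass at $x$ evenly between $x-z_0$ and $x-z_1$.

Suppose that $\gamma'$ has the same marginals and costs no more for $k$ and for $f$. Then $\lambda_{\gamma'}$ is concentrated on $[z_0,z_1]$. The integral of $\ell$ depends only on the marginals, so $\int(f-\ell)\,d\lambda_{\gamma'}\le0$, and $\lambda_{\gamma'}$ is concentrated on $\{z_0,z_1\}$. Since $B-z_0$ and $B-z_1$ are disjoint, $y$ determines $x$. Thus $\gamma'=\gamma$, which is not induced by a map.
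\end{proof}

\subsection{Sources with a singular projection}
For smooth strictly convex costs it is enough that $\mu$ vanish on Lipschitz hypersurfaces \cite{GaMc}. Theorem \ref{main} requires much more.

\begin{thm}\label{necessary}
Let $d\ge2$ and $\mu\in\Pone$. Assume that the orthogonal projection of $\mu$ on some hyperplane is not absolutely continuous. Then there are $\nu\in\Pone$ and a convex cost $c\in C^1(\R^d)$ such that the optimal cost is finite and no optimal plan is induced by a map.
\end{thm}

We first choose coordinates. After a rotation, there is a smallest $j\le d-1$ such that the law of $(x_1,\dots,x_j)$ under $\mu$ charges a Lebesgue null Borel set $E\subset\R^j$. By Fubini's theorem and the minimality of $j$, we may discard those sections of $E$ in the direction $x_j$ which are not null. Write $x=(a,v,t)\in\R\times\R^{d-2}\times\R$ with $a=x_j$ and $t=x_d$. By inner regularity, there are a compact set $F\subset\R\times\R^{d-2}$, all of whose sections $F_v\subset\R$ are null, and a closed cube $Q_0$ such that $K_0:=(F\times\R)\cap Q_0$ has measure $m:=\mu(K_0)>0$. Gradients will be written $(P,r)\in\R^{d-1}\times\R$, and $P^1$ is the component dual to $a$.

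\begin{lem}\label{cantor}
There are a compact set $K$ with $\mu(K)>0$, affine functions $\ell_x$ depending continuously on $x\in K$, with gradients $(P_x,r_x)$, and convex Lipschitz functions $A,B$ on $\R^{d-1}$ such that, for $x,x'\in K$,
$$r_x=A(P_x)-B(P_x),\qquad\ell_x(x)>\ell_{x'}(x)\ \text{ if }x'\ne x.$$
\end{lem}

\begin{proof}
We construct by induction finite families $\Q_n$ of disjoint closed boxes, affine functions $\ell_Q$ with gradients $(P_Q,r_Q)$ for $Q\in\Q_n$, and convex functions $A_n,B_n$, such that:
\begin{enumerate}
\item[(a)] $\mu(K_0\cap\bigcup\Q_n)>m/2$;
\item[(b)] $\ell_Q>\ell_{Q'}$ on $Q$ for distinct $Q,Q'\in\Q_n$;
\item[(c)] the points $P_Q$ are distinct, $|P_Q|<1$, and $A_n-B_n\equiv r_Q$ near $P_Q$.
\end{enumerate}
We start from $\Q_0=\{Q_0\}$ with all functions equal to zero. Each step uses three small parameters, chosen in the order $\kappa$, $\delta$, $\eps$.

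\emph{The boxes.} For $Q\in\Q_n$ pick $t_Q$ in the middle third of its $t$-side, with $\mu(\{t=t_Q\})=0$. Deleting $(t_Q-\kappa,t_Q+\kappa)$ from this side leaves a lower interval $J_Q^-$ and an upper interval $J_Q^+$. We fix $\kappa>0$ so small that these are nondegenerate and (a) survives the deletions.

Let $0<\delta<2^{-n}$. Since $F$ is compact with null sections, every $v$ has a neighbourhood over which all sections lie in one finite union of intervals of total length less than $\delta$. Cut the $v$-side of each $Q$ by a sufficiently fine grid of $\mu$-null hyperplanes, and delete margins around them so thin that (a) survives. We obtain closed cells $V_\alpha$ of diameter less than $\delta$. For each cell there are finitely many disjoint nondegenerate closed intervals $I_{\alpha i}$ in the $a$-side of $Q$, with $\sum_i|I_{\alpha i}|<\delta$, which cover the part of $F_v$ in that side for all $v\in V_\alpha$. The index $\alpha$ runs over the cells of all the boxes; if $d=2$ there is one index per box. The family $\Q_{n+1}$ consists of the boxes
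$$Q_{\alpha i\pm}:=I_{\alpha i}\times V_\alpha\times J_Q^\pm,$$
where $Q$ is the box to which $\alpha$ belongs. It satisfies (a).

\emph{The affine functions.} For the cells of one box $Q$, choose affine functions $f_\alpha(v)$ with distinct gradients such that $f_\alpha>f_{\alpha'}$ on $V_\alpha$ for $\alpha'\ne\alpha$. For each $\alpha$, choose affine functions $g_{\alpha i}(a)$ with distinct slopes such that $g_{\alpha i}>g_{\alpha i'}$ on $I_{\alpha i}$ for $i'\ne i$. In both cases one can take the pieces of a convex piecewise affine function that breaks in the gaps. With $a_{\alpha i}$ the midpoint of $I_{\alpha i}$, set
$$u_{\alpha i}:=t-t_Q+\frac{\kappa\,(a-a_{\alpha i})}{|I_{\alpha i}|},\qquad
\ell_{\alpha i\pm}:=\ell_Q+\eps f_\alpha+\eps^3g_{\alpha i}\pm\eps^4u_{\alpha i}.$$
Since $\pm u_{\alpha i}\ge\kappa/2$ on $Q_{\alpha i\pm}$, property (b) holds for small $\eps$. With $P_\alpha:=P_Q+(0,\eps\nabla f_\alpha)$, the new gradients are
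$$P_{\alpha i\pm}=P_\alpha+\Big(\eps^3g'_{\alpha i}\pm\frac{\eps^4\kappa}{|I_{\alpha i}|},\,0\Big),\qquad r_{\alpha i\pm}=r_Q\pm\eps^4.$$
For small $\eps$ the points $P_{\alpha i\pm}$ are distinct, lie in the open unit ball, and lie in an open set on which $A_n-B_n\equiv r_Q$.

\emph{The convex functions.} Fix an odd, compactly supported, continuous piecewise affine function $\omega$ equal to $1$ near $1$, and let $C$ be the total variation of $\omega'$. Put
$$\beta_\alpha(P):=\sum_i\eps^4\,\omega\Big(\frac{|I_{\alpha i}|}{\eps^4\kappa}\big(P^1-P^1_Q-\eps^3g'_{\alpha i}\big)\Big).$$
For small $\eps$ the terms have disjoint supports, so $\beta_\alpha\equiv\pm\eps^4$ near $P_{\alpha i\pm}$. As a function of $P^1$, $\beta_\alpha$ is supported within $O(\eps^3)$ of $P^1_Q$, and its derivative has total variation at most $C\delta/\kappa$. Integrating twice from $-\infty$ the positive and negative parts of $\beta_\alpha''$, we write $\beta_\alpha=\beta_\alpha^1-\beta_\alpha^2$. For $h=1,2$ the function $\beta_\alpha^h$ is convex and $C\delta/\kappa$-Lipschitz, and
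$$0\le\beta^h_\alpha(P)\le\frac{C\delta}\kappa\,|P^1-P^1_Q|+O(\eps^3).$$
Define the convex functions
$$D^h(P):=\max_\alpha\Big\{\beta^h_\alpha(P)+2^{-n}\big(|P|^2-|P-P_\alpha|^2\big)\Big\}.$$
We compare the terms of this maximum at $P=P_{\alpha i\pm}$, after subtracting $2^{-n}|P|^2$.
\begin{itemize}
\item The term $\alpha$ is at least $-O(\eps^6)$.
\item A term $\alpha'\ne\alpha$ of the same box is at most $O(\eps^3)-2^{-n}\eps^2|\nabla f_\alpha-\nabla f_{\alpha'}|^2$.
\item A term of another box $Q'$ is at most $2C\delta/\kappa-2^{-n}|P_Q-P_{Q'}|^2+O(\eps)$.
\end{itemize}
We choose $\delta$ so that $2C\delta/\kappa$ is less than $2^{-n}$ and less than all the numbers $2^{-n}|P_Q-P_{Q'}|^2$ with $Q\ne Q'$. Then, for small $\eps$, the term $\alpha$ is strictly the largest, and $D^1-D^2\equiv\pm\eps^4$ near $P_{\alpha i\pm}$. Thus $A_{n+1}:=A_n+D^1$ and $B_{n+1}:=B_n+D^2$ satisfy (c). Moreover, $|D^h(0)|$ and the Lipschitz constant of $D^h$ are at most $3\cdot2^{-n}$.

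\emph{The limit.} Let $\eta_n\in(0,1]$ be a lower bound for the differences in (b) at stage $n$, with $\eta_n\le\eta_{n-1}$. We also take $\eps$ so small that $|\ell_{\alpha i\pm}-\ell_Q|\le2^{-n-3}\eta_n$ on $Q_0$.

The set $K:=\bigcap_n\bigcup\Q_n$ is compact and $\mu(K)\ge m/2$. For $x\in K$ let $Q_n(x)\in\Q_n$ be the box containing $x$, and let $\ell_x:=\lim_n\ell_{Q_n(x)}$. The limit is uniform in $x$, so $\ell_x$ depends continuously on $x$, and $|\ell_x-\ell_{Q_n(x)}|\le\eta_n/4$ on $Q_0$. The diameters of the boxes tend to zero. So two points $x\ne x'$ of $K$ lie in different boxes at some stage $n$, and then $\ell_x(x)-\ell_{x'}(x)\ge\eta_n/2$. Finally, $A_n$ and $B_n$ converge locally uniformly to convex Lipschitz functions $A$ and $B$, and (c) gives $r_x=A(P_x)-B(P_x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{necessary}]
Take $M$ such that $M(1+|x'|)\ge\ell_x(x')+1+|x'|$ for all $x\in K$ and $x'\in\R^d$. Let $g(x'):=\ell_{x'}(x')$ on $K$ and $g(x'):=M(1+|x'|)$ elsewhere, and let $\Phi$ be the convex envelope of $g$. For $x\in K$ and $\delta>0$, Lemma \ref{cantor} and compactness give $\eta>0$ such that
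$$g\ge\ell_x+\eta\,(|\cdot-x|-\delta)_+.$$
The right-hand side is convex, so the same bound holds for $\Phi$. Thus $\Phi$ is a finite convex function of linear growth, hence Lipschitz, and
\begin{equation}\label{exposed}
\Phi(x)=\ell_x(x),\qquad\Phi(x')>\ell_x(x')\ \text{ for all }x'\in\R^d\setminus\{x\}\qquad(x\in K).
\end{equation}

For $p=(P,r)$ define
$$H(p):=\tfrac12|p|^2+\max\{A(P),\,B(P)+r\},\qquad c(z):=H^*(-z).$$
Since $H$ is finite and strongly convex, $c$ is convex, superlinear and of class $C^1$. Choose a Borel selection $p(x)\in\partial\Phi(x)$ with $p(x)=(P_x,r_x)$ on $K$. For $x\in K$ the two terms of the maximum are equal at $p(x)$, so $\partial H(p(x))$ contains two points whose last coordinates differ by $1$. We can therefore choose Borel selections $q_0(x),q_1(x)\in\partial H(p(x))$ on $\R^d$ which are different on $K$. Let $\gamma$ split the mass of $\mu$ at $x$ evenly between $x+q_0(x)$ and $x+q_1(x)$, and let $\nu$ be its second marginal. The displacements are bounded, so $\nu\in\Pone$ and $\gamma$ has finite cost.

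Consider the Lipschitz function
\begin{equation}\label{psi}
\psi(y):=\min_{x'\in\R^d}\{\Phi(x')+c(x'-y)\}.
\end{equation}
If $y=x+q_i(x)$, then $p(x)\in\partial H^*(y-x)$. For every $x'$ we thus have
$$\Phi(x')\ge\Phi(x)+p(x)\cdot(x'-x),\qquad c(x'-y)\ge c(x-y)-p(x)\cdot(x'-x).$$
So $x$ attains the minimum in \eqref{psi}, and by \eqref{exposed} it is the only minimizer when $x\in K$. It follows that $\gamma$ is optimal, and that every optimal plan is concentrated on pairs $(x',y)$ such that $x'$ attains the minimum in \eqref{psi}.

Let $U$ be the Borel set of those $y$ for which the minimizer is unique. All optimal plans have second marginal $\nu$, so they coincide on $\R^d\times U$. The restriction of $\gamma$ to $K\times\R^d$ is concentrated on this set. Hence every optimal plan is at least this restriction, and splits the mass at $\mu$-a.e.\ point of $K$.
\end{proof}

\begin{cor}
Let $d\ge2$ and let $\mu\in\Pone$ be a product of $d$ measures on the line. The conclusion of Theorem \ref{main}(ii) holds for all $\nu\in\Pone$ if and only if $\mu\ll\Leb^d$.
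\end{cor}

\begin{proof}
If $\mu$ is not absolutely continuous, then neither is one of its factors, nor its projection on a coordinate hyperplane containing the corresponding axis. For an optimal plan in Theorem \ref{necessary}, a map $T_-$ would be optimal too, which is impossible. The other implication is Theorem \ref{main}.
\end{proof}

\begin{rmk}
A singular product measure can vanish on all sets of Hausdorff dimension less than $d$, so no condition on the dimension of $\mu$ can replace absolute continuity. For measures that are not products, a gap remains between Theorems \ref{main} and \ref{necessary}. We do not know whether, for $d\ge2$, some singular $\mu$ satisfies the conclusion of Theorem \ref{main} for all $\nu$.
\end{rmk}

\end{document}
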